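\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Soliton resolution for the Gardner equation in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the focusing Gardner equation, that is, the focusing mKdV equation on a nonzero constant background, for all data in $H^1(\R)$. No weight, smallness or spectral assumption is imposed. Up to radiation which decays uniformly, every solution separates into explicit structures made of solitons, breathers and algebraic solitons. The last are not associated with eigenvalues. They are controlled by a conserved integer which appears in a trace formula for $L^2$ potentials. We also characterize the solutions which decay, and obtain asymptotic stability of breathers of any velocity.
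\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the large-time behavior of real solutions to the focusing Gardner equation
\begin{equation}\label{G}
u_t+u_{xxx}+12uu_x+6u^2u_x=0,\qquad u(x,0)=u_0(x).
\end{equation}
Every equation $u_t+u_{xxx}+(c_2u^2+c_3u^3)_x=0$ with $c_2\ne0$ and $c_3>0$ reduces to \eqref{G} by scaling. Equivalently, $1+u(x-6t,t)$ solves the focusing modified Korteweg--de Vries (mKdV) equation with nonzero boundary conditions. We use the following facts about the Cauchy problem, see Kato \cite{Ka}, Kenig--Ponce--Vega \cite{KPV} and Alejo \cite{Al1}. Data in $H^1$ produce solutions in $C(\R;H^1)$, which are bounded in terms of $\|u_0\|_{H^1}$ and depend continuously on $u_0$ over bounded time intervals. Schwartz data produce Schwartz solutions.

Long-time asymptotics for integrable equations are classically obtained by inverse scattering \cite{ES,DZ}. For the focusing mKdV equation on the zero background, Chen and Liu \cite{CL} proved resolution into solitons, breathers and radiation. Their data lie in a weighted Sobolev space and are generic: there are finitely many eigenvalues, all simple and with distinct velocities, and no spectral singularities. Inverse scattering and steepest descent on nonzero backgrounds rest on hypotheses of the same kind, see for example \cite{ZY,MF}. For the stability of breathers see \cite{AM,Al2}.

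The soliton resolution conjecture, however, is about all solutions of finite energy. There has been much recent progress for the Benjamin--Ono equation \cite{GGM,PT} and the Calogero--Moser derivative NLS equation \cite{TZ}, which have self-adjoint Lax operators and explicit solution formulas. For \eqref{G} we know of no earlier result covering general data. Two features separate this equation from both KdV and mKdV.
\begin{enumerate}
\item[(i)] The inverse transmission coefficient satisfies $|a|\ge1$ for KdV and $|a|\le1$ for mKdV. For \eqref{G} both occur, on different parts of the continuous spectrum. Thus the Lax operator is not self-adjoint, and the Jost functions are not bounded a priori.
\item[(ii)] Equation \eqref{G} has the stationary solution $-4/(1+4x^2)\in H^1$, the algebraic soliton \cite{PG}. It has no discrete eigenvalue and its classical transmission coefficient is identically one. So eigenvalues and reflection do not account for the long-time behavior.
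\end{enumerate}

We do not use a Riemann--Hilbert problem. We show that all local limits of the solution are reflectionless, and then classify these limits. This plan is modeled on Remling's theorem \cite{Re} on right limits of Jacobi matrices, and limit profiles are also used in \cite{PT}. The use of trace formulas for $L^2$ potentials comes from Deift--Killip \cite{DK} and Killip--Simon \cite{KS}, and Lemma \ref{measure} adapts an argument from Tao--Thiele \cite{TT}. We remove eigenvalues by Darboux transformations, as in Koch--Tataru \cite{KT} and Bahouri--Perelman \cite{BP}. The latter paper finds a related quantization of mass for the derivative NLS equation.

\subsection{Notations}
We write $\sigma_1,\sigma_3$ for the Pauli matrices, $J=\sigma_3\sigma_1$ and $\HH=\{\re\ka>0\}$. Set
\[
\zeta=\sqrt{1+\ka^2},\qquad z=\zeta+\ka,\qquad \gamma=\zeta/\ka,\qquad v(\ka)=4(\re\ka)^2-12(\im\ka)^2 .
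\]
The root is holomorphic off $[-i,i]$ with $\zeta\sim\ka$ at infinity. On $[-i,i]$ we take boundary values from $\HH$, so that $\zeta\in[0,1]$. For $k\in\HH$, $\alpha(k)\in(0,\pi)$ is the angle subtended at $k$ by $[-i,i]$. A \emph{potential} is a real function in $L^2(\R)$.

\subsection{The direct scattering problem}
With $q=1+u$, equation \eqref{G} is the compatibility condition of
\begin{align}
\psi_x&=\cU\psi,\qquad \cU=\begin{pmatrix}\zeta&q\\-\bar q&-\zeta\end{pmatrix},\label{Lx}\\
\psi_t&=\big[(6-4\zeta^2-2q^2)\cU-2\zeta q_x\sigma_1-q_{xx}J\big]\psi .\label{Lt}
\end{align}
The matrix $\cU_0=\zeta\sigma_3+J$ has eigenvalues $\pm\ka$ and eigenvectors $e_+=(z,-1)$, $e_-=(1,-z)$. In this basis \eqref{Lx} reads
\begin{equation}\label{phi}
\phi_x=\big[(\ka-u/\ka)\sigma_3-\gamma uJ\big]\phi .
\end{equation}
Let $\Phi_x=\ka-u/\ka$. The Jost vectors $m^-=(A^-,B^-)$ and $m^+=(B^+,A^+)$ are defined by requiring that $e^{\mp\Phi}m^\pm$ solve \eqref{phi}, with $m^-(-\infty)=(1,0)$ and $m^+(+\infty)=(0,1)$. They exist for every potential and every $\ka\in\HH$. Put
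\[
a[u](\ka)=\det(m^-,m^+).
\]
This function is conserved by \eqref{G} and is real for real $\ka$. Its zeros $k\in\HH$ with $\im k\ge0$, repeated according to multiplicity, are the \emph{eigenvalues} of $u$. For real and non-real $k$ respectively, define
\begin{align*}
a_k(\ka)&=\frac{\ka-k}{\ka+k}\,e^{2\arctan (k)/\ka},& M_k&=4(k-\arctan k),\\
a_k(\ka)&=\frac{(\ka-k)(\ka-\bar k)}{(\ka+k)(\ka+\bar k)}\,e^{-2\alpha(k)/\ka},& M_k&=8\re k+4\alpha(k).
\end{align*}
In both cases $a_k(i)=1$.

\begin{theorem}\label{trace}
For every potential $u$ there are a unique integer $N=N[u]\ge0$ and a unique even finite measure $\nu^0\ge0$, with no atoms at $0,\pm1$, such that
\[
a[u](\ka)=e^{-2\pi N/\ka}\prod_k a_k(\ka)\,\exp\Big(-\gamma^2\int_\R\frac{\ka\,d\nu^0(y)}{\ka^2+y^2}\Big),
\]
where $k$ runs over the eigenvalues. The measure $\nu^0$ is absolutely continuous on $(-1,1)$, and
\begin{equation}\label{mass}
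\|u\|_{L^2}^2=4\pi N+\sum_kM_k+2\nu^0(\R).
\end{equation}
\end{theorem}

We call $N[u]$ the \emph{charge}, and we call $u$ \emph{reflectionless} if $\nu^0=0$.

\subsection{Solitons, breathers and algebraic solitons}
Let $q$ be complex-valued and $\re\lambda\ge0$. Let $P(x)$ be the orthogonal projection onto a nonzero solution $\chi$ of \eqref{Lx} at $\zeta=\lambda$. The \emph{Darboux step} with parameter $\lambda$ is
\begin{equation}\label{Darb}
\tilde q=q+4(\re\lambda)P_{12},\qquad D(\zeta)=\zeta+\bar\lambda-2(\re\lambda)P .
\end{equation}
The matrix $D$ maps solutions of \eqref{Lx} for $q$ to solutions for $\tilde q$, see \cite{MS}. The inverse transformation is the step with parameter $\lambda$ and projection $1-P$. Note that $|\tilde q-q|\le2\re\lambda$.

\begin{definition}
A \emph{multi-soliton} is a reflectionless potential $W$ with finitely many eigenvalues such that $1+W$ is obtained from one of the constants $\pm1$ by the following Darboux steps: one with parameter $\zeta(k)$ for each zero $k\in\HH$ of $a[W]$, and at most $2N[W]$ with parameters in $(0,1]$.
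\end{definition}

Multi-solitons are explicit rational functions of $x$ and of finitely many exponentials. One step gives the translates of
\[
Q_k^\pm(x)=\frac{2k^2}{1\pm\sqrt{1+k^2}\cosh 2kx}\quad(k>0),\qquad Q_0(x)=-\frac4{1+4x^2}.
\]
The solitons $Q_k^\pm$ have eigenvalue $k$ and velocity $v(k)$. The positive soliton $Q_k^+$ has charge $0$, while $Q_k^-$ and $Q_0$ have charge $1$. For non-real $k$, two steps built from $\chi=e^{kx}e_++ce^{-kx}e_-$, $c\neq0$, and $\bar\chi$ give a \emph{breather}. It has eigenvalue $k$, charge $0$ and velocity $v(k)$, which can have either sign.

\subsection{Main results}
\subsubsection{Long-time asymptotics}

\begin{theorem}\label{main}
Let $u$ solve \eqref{G} with $u_0\in H^1(\R)$, and let $t_n\to\infty$ be any sequence. After passing to a subsequence, there are at most countably many reflectionless potentials $w_l\in H^1$, and centers $x_n^l$ with $|x_n^l-x_n^{l'}|\to\infty$ for $l\ne l'$, such that
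\begin{equation}\label{dec}
\lim_{L\to\infty}\limsup_{n\to\infty}\Big\|u(\cdot,t_n)-\sum_{l\le L}w_l(\cdot-x_n^l)\Big\|_{L^\infty(\R)}=0 .
\end{equation}
They have the following properties.
\begin{enumerate}
\item The eigenvalues of the $w_l$, taken together, are exactly those of $u_0$, with multiplicity. Also $\sum_lN[w_l]\le N[u_0]$.
\item If $k$ is an eigenvalue of $w_l$, then $x_n^l/t_n\to v(k)$.
\item If $w_l$ has finitely many eigenvalues, it is a multi-soliton. Otherwise it is a uniform limit of multi-solitons with charge at most $N[w_l]$ and eigenvalues among those of $w_l$.
\end{enumerate}
\end{theorem}

By (2), the second alternative in (3) requires infinitely many eigenvalues with the same velocity. Since $t_n$ is arbitrary, the theorem describes all large times. Without degeneracies it takes the familiar form.

\begin{corollary}\label{cont}
Suppose that $N[u_0]=0$ and that the eigenvalues $k_1,k_2,\dots$ of $u_0$ are simple and have distinct velocities. Then there are positions $x_j(t)=v(k_j)t+o(t)$, and positive solitons or breathers $W_j(\cdot,t)$ with eigenvalue $k_j$ and half of their mass on each side of the origin, such that
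\[
\lim_{L\to\infty}\limsup_{t\to\infty}\Big\|u(\cdot,t)-\sum_{j\le L}W_j(\cdot-x_j(t),t)\Big\|_{L^\infty}=0 .
\]
\end{corollary}

\begin{corollary}\label{decay}
If $u_0\in H^1$ has no eigenvalue and $N[u_0]=0$, then $\|u(t)\|_{L^\infty}\to0$. In every other case $\inf_t\|u(t)\|_{L^\infty}>0$.
\end{corollary}

\begin{remark}
Unlike \cite{CL}, we give no rate or formula for the radiation. Even the Airy flow has no decay rate on $H^1$. We also do not determine the velocity of a profile without eigenvalues, nor whether the inequality in (1) can be strict.
\end{remark}

\subsubsection{Asymptotic stability}

\begin{corollary}
Let $W$ be a breather of any velocity, or a positive soliton, with eigenvalue $k_0$, and let $\eps>0$. If $u_0\in H^1$ is close enough to $W$ in $L^2$, then it has a simple eigenvalue $k_1$ with $|k_1-k_0|<\eps$. In Theorem \ref{main} one profile carries $k_1$, and the others have total mass less than $\eps$. If no other eigenvalue has velocity $v(k_1)$, that profile is exactly a breather, respectively a positive soliton.
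\end{corollary}

\begin{proof}
The continuity of $a[u]$ and Hurwitz's theorem give $k_1$. Since $\|W\|_{L^2}^2=M_{k_0}$, the remaining terms of \eqref{mass} have small sum. In particular $N[u_0]=0$. Now apply Theorem \ref{main} and Proposition \ref{class}.
\end{proof}

\section{Jost functions}

By \eqref{phi}, the vector $m^-=(A,B)$ solves
\begin{equation}\label{AB}
A_x=-\gamma uB,\qquad B_x=-2(\ka-u/\ka)B+\gamma uA .
\end{equation}
So does $(A^+,B^+)$ after the reflection $x\mapsto-x$.

\begin{lemma}\label{jost}
Let $u$ be a potential.
\begin{enumerate}
\item[(a)] The vectors $m^\pm$ exist, do not vanish, and are holomorphic in $\HH$. They depend continuously on $u\in L^2$, locally uniformly in $\ka$. The functions $B^\pm$ lie in $L^2(\R)$ and vanish at infinity, and $A^\pm(x)=a[u\one_{\pm(\cdot-x)>0}]$.
\item[(b)] With $\eta=|\im\gamma|+|\ka|^{-2}\re\ka$, both $\log|m^\pm|$ and $\log|a|$ are at most
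\[
\int_\R\min\Big(\frac{\eta^2u^2}{2\re\ka},\,2\eta|u|\Big)dx .
\]
\item[(c)] As $\ka\to+\infty$, $2\kappa(1-a)\to\|u\|_{L^2}^2$. As $\eps\downarrow0$, $a(i+\eps)\to1$, uniformly on compact sets of potentials.
\item[(d)] For compact $K\subset\HH$ there is $c>0$ such that $a\ne0$ on $K$ whenever $\|u\|_{L^\infty}\le c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write
\begin{equation}\label{volt}
A=1-\gamma\int_{-\infty}^xuB,\qquad B=(\one_{x>0}e^{-2\ka x})*(\gamma uA+2uB/\ka).
\end{equation}
This is a contraction for $(A,B)\in L^\infty\times(L^2\cap L^\infty)$ on a half-line where $u$ is small in $L^2$. We continue the solution by \eqref{AB}. Every solution $m=(A,B)$ of \eqref{AB} satisfies
\begin{equation}\label{energy}
\tfrac12\partial_x|m|^2\le-2\re\ka\,|B|^2+2\eta|u||B||m| .
\end{equation}
This gives the bound on $m^\pm$ in (b). The rest of (a) and (b) follows from \eqref{volt} and $a=A^-(+\infty)$.

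As $\ka\to+\infty$, (b) and \eqref{volt} show that $m^-\to(1,0)$ uniformly and $2\ka B\to u$ in $L^2$. This gives the first limit in (c). For $\ka=i+\eps$ we have $|\gamma|^2\lesssim\eps$. Moreover $|\exp(-2\int_y^x(\ka-u/\ka))|\lesssim e^{-\eps(x-y)}$ for $y<x$, by Cauchy--Schwarz. Hence
\[
\|A-1\|_{L^\infty}\lesssim\|A\|_{L^\infty}\iint\eps e^{-\eps|x-y|}|u(x)u(y)|\,dx\,dy .
\]
The integral tends to zero uniformly on compact subsets of $L^2$.

If $a(\ka)=0$, then \eqref{phi} has a nonzero solution in $L^2$. It satisfies $\re\ka\,\|\phi\|_{L^2}\le(|\gamma|+|\ka|^{-1})\|u\|_{L^\infty}\|\phi\|_{L^2}$, which proves (d).
\end{proof}

Let $\ka>0$. Denote by $\vartheta^\pm(x,\ka)$ the polar angles of the real solutions of \eqref{Lx} which correspond to $m^\pm$. They are continuous, with $\vartheta^-(-\infty)=-\arctan(1/z)$ and $\vartheta^+(+\infty)=-\arctan z$, and they solve
\begin{equation}\label{pruf}
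\vartheta_x=-q-\zeta\sin2\vartheta .
\end{equation}
Fix $x$ and put $\delta(\ka)=\vartheta^+-\vartheta^-$. Then $\delta(+\infty)=-\pi/2$, and $a$ is a nonvanishing multiple of $\sin\delta$. The \emph{level} of a real eigenvalue $k$ is the integer $\ell=\delta(k)/\pi$. Its eigenfunction $\chi$ turns through the total angle
\begin{equation}\label{turn}
-\arctan k-\pi\ell .
\end{equation}
The largest real eigenvalue has level $0$ or $-1$. Differentiating \eqref{pruf} for the potential $u+sg$, we find at a real eigenvalue
\begin{equation}\label{var}
|\chi(x)|^2\,\partial_\zeta\delta=2\int\chi_1\chi_2,\qquad |\chi(x)|^2\,\partial_s\delta=\int g|\chi|^2 .
\end{equation}

\section{The trace formula}

Let $\cA$ be the class of functions
\begin{equation}\label{rep}
f=\prod_ka_k\cdot\exp\Big(-\gamma^2\int\frac{\ka\,d\nu_f(y)}{\ka^2+y^2}\Big),\qquad \mathfrak m(f):=\sum_kM_k+2\nu_f(\R)<\infty,
\end{equation}
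where $\nu_f\ge0$ is even. Atoms of size $\pi N$ at $\pm1$ give the factor $e^{-2\pi N/\ka}$.

Put $y_k=0$ for real $k$ and $y_k=\max(1,\im k)$ otherwise. If $k$ leaves the compact subsets of $\HH$ while $M_k$ stays bounded, then
\begin{equation}\label{exp}
\log a_k(\ka)=-\frac{M_k}2\Big(\frac{\gamma^2\ka}{\ka^2+y_k^2}+o(1)\Big)
\end{equation}
locally uniformly in $\ka$. For real $k$ this is Taylor's formula. For non-real $k$ use
\begin{equation}\label{sin}
|k^2+1|\sin\alpha(k)=2\re k .
\end{equation}
It gives $\re k=o(\alpha)$ if $k$ tends to $[0,i]$, $\alpha\sim2\re k/(y^2-1)$ if $k\to iy$ with $y>1$, and $\log a_k=O(|k|^{-2}\re k)$ if $k\to\infty$. In particular the product in \eqref{rep} converges.

The zeros of $f$ determine the product, and Stieltjes inversion then determines $\nu_f$. Thus $\nu_{fg}=\nu_f+\nu_g$. We say that $f$ \emph{divides} $fg$ when $f,g\in\cA$. Near a point $iy$ with $y\ne0,\pm1$, \eqref{rep} is the usual canonical factorization, up to a factor which is holomorphic across the axis and unimodular on it. Hence, away from $0,\pm1$ and as $\eps\downarrow0$,
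\begin{gather}
\log|f(iy+\eps)|\,dy\to-\pi\gamma^2(iy)\,d\nu_f\quad\text{vaguely},\label{bd}\\
\limsup\eps\log|f(iy+\eps)|=-\gamma^2(iy)\,\nu_f(\{y\}).\label{atom}
\end{gather}

\begin{lemma}\label{classA}
\begin{enumerate}
\item[(a)] A sequence $f_n\in\cA$ with bounded $\mathfrak m(f_n)$ has a subsequence converging locally uniformly to some $f\in\cA$. Along it, $\nu_{f_n}\to\nu_f$ vaguely on $(0,1)$.
\item[(b)] Let $f\in\cA$. Then $-2\ka\log f\to\mathfrak m(f)$ as $\ka\to+\infty$, and $f(i+\eps)\to e^{2i\nu_f(\{1\})}$ as $\eps\downarrow0$. Also $|\ka|^3\log|f|\to\nu_f(\{0\})$ as $\ka\to0$ with $\arg\ka=\pi/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each compact subset of $\HH$ contains boundedly many zeros, and we may assume that these converge. If a non-real $k$ tends to a real $k'>0$, then $a_k\to a_{k'}^2e^{-2\pi/\ka}\in\cA$. By \eqref{exp}, each escaping zero may be replaced by atoms of size $M_k/4$ at $y_k$ and $-y_k$. These lie outside $(0,1)$. Now take a vague limit of the measures.

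(b) Each limit holds for a single factor $a_k$ and for a point mass, so it suffices to check dominated convergence. The kernel in \eqref{rep}, multiplied by $\ka$, $1$ and $\ka^3$ respectively, is bounded along the three paths. The corresponding bounds for the zeros are
\[
|\ka\log a_k|\lesssim M_k,\qquad |a_k(i+\eps)-1|\lesssim M_k,\qquad |\ka|^3\big|\log|a_k|\big|\lesssim M_k .
\]
The second uses $\re k/|k-i|\lesssim M_k$ for non-real $k$, which follows from \eqref{sin}. In the third we leave aside the non-real zeros in the unit disc, which are finite in number because $\alpha>\pi/2$ there.
\end{proof}

The positivity of the charge is a statement of Levinson type.

\begin{lemma}\label{lev}
If $u\in C_c^\infty$, then $a[u]$ has the form stated in Theorem \ref{trace}, with $N\ge0$. If $\delta'<0$ at every real eigenvalue, then $N=0$.
\end{lemma}

\begin{proof}
Let $I=\int u$ and $a^0=ae^{-I/\ka}$. This is the Wronskian of the solutions equal to $e^{\pm\ka x}e_\pm$ near $\mp\infty$, divided by $\det(e_+,e_-)=-2\ka z$. It is holomorphic in $\C\setminus\{0\}$, since the Neumann series of $A$ is even in $\gamma$. It has at most a simple pole at $0$ and tends to $1$ at infinity in $\overline\HH$.

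For $\ka=iy$, \eqref{AB} gives $|A|^2+\gamma^2|B/\gamma|^2=1$. Here $B/\gamma$ is bounded near $y=\pm1$ and is $O(1/y)$ at infinity. So $|a|\ge1$ for $0<|y|<1$, $a(i)=1$, and
\[
d\nu^0=-\frac{\log|a(iy)|}{\pi\gamma^2(iy)}\,dy
\]
is a finite nonnegative measure. Factor $a^0$ into a finite Blaschke product and an outer function, and use $\gamma^2(\ka)-\gamma^2(iy)=(\ka^2+y^2)/(\ka y)^2$. This gives the representation with some real $N$, and $a(i)=1$ makes $N$ an integer.

Let $\mathcal P$ be the path from $+\infty$ to $0$ along the real axis and then to $i$ along the imaginary axis. It avoids $0$ and the real zeros by small arcs in the first quadrant. The argument of each $a_k$ has increment zero along $\mathcal P$, and so has that of the factor containing $\nu^0$. Therefore $\arg a^0$ has increment $2\pi N+I$.

We compute this increment in another way. Let $\psi=e^{\ka x}e_+$ near $-\infty$, and put
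\[
\Xi(x,\zeta)=e^{-\ka x}\,\frac{\psi_1-i\psi_2}{z+i},\qquad 0\le\zeta<\infty,\quad \ka\in[0,\infty)\cup[0,i].
\]
For real $\zeta$ the quantity $\im\bar\psi_1\psi_2=\im z\ge0$ is independent of $x$. Thus $|\psi_1-i\psi_2|\ge|\psi|>0$, and $\Xi$ has a continuous argument which vanishes for $x$ near $-\infty$. Also $\Xi\to1$ as $\zeta\to\infty$, and $\Xi(x,0)=\exp(i\int_{-\infty}^xu)$.

Fix $x$ to the right of the support. Then $\arg\Xi=I$ at $\ka=i$, while $\arg\Xi=\delta(\ka)+\arctan\ka$ for $\ka>0$. Write $\psi=a^0e^{\ka x}e_++\beta e^{-\ka x}e_-$. On $(0,i]$ we have $|\beta|<|a^0|$ and
\[
\frac\Xi{a^0}=1+\frac{\beta}{a^0}\,e^{-2\ka x}\,\frac{1+iz}{z+i}.
\]
This quotient has positive real part and equals $1$ at $\ka=i$.

Let $n$ be the number of real eigenvalues. The increment of $\arg a^0$ is $\pi n$ along the real axis. It is $0$ or $-\pi/2$ around the origin. Along $(0,i]$ it is within $\pi/2$ of $I-\delta(0+)$. Hence
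\[
\big|2\pi N-\pi n+\delta(0+)\big|\le\pi,\qquad 2\pi N\le\pi n-\delta(0+)+\pi/2 .
\]
As $\ka$ decreases, $\delta$ starts from $-\pi/2$ and meets $\pi\mathbb Z$ at most $n$ times. So $\delta(0+)\le\pi n$, which gives $N\ge0$. If $\delta'<0$ at every real eigenvalue, then $\delta(0+)\ge\pi(n-1)$, which gives $N=0$.
\end{proof}

By Lemmas \ref{jost}(c) and \ref{classA}(b), $\mathfrak m(a[u])=\|u\|_{L^2}^2$ whenever $a[u]\in\cA$. By density and Lemma \ref{classA}(a), it follows that $a[u]\in\cA$ for every potential. We write $\nu[u]=\nu_{a[u]}$.

For integrable potentials the Jost vectors are continuous up to $(0,i)$, where $|A^\pm|^2-|B^\pm|^2=1$. By \eqref{bd},
\begin{equation}\label{L1}
\log|a[u](iy)|\,dy=\pi|\gamma(iy)|^2\,d\nu[u]\quad\text{on }(0,1).
\end{equation}

\begin{lemma}\label{measure}
Let $u_n$ be integrable potentials which converge in $L^2$, and let $Y\subset(0,1)$ be a compact interval. Then $m^\pm[u_n](0,iy)$ converge in measure on $Y$, and $\log|a[u_n](iy)|$ is uniformly integrable on $Y$.
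\end{lemma}

\begin{proof}
On $iY$, the propagator of \eqref{phi} over an interval belongs to $SU(1,1)$. Its norm is at most $2|a|$, with $a$ computed from the restriction of the potential to the interval. By \eqref{L1}, these norms are bounded in measure, uniformly in $n$ and in the interval.

Choose $R$ so that every $u_n$ has mass at most $\eps$ outside $[-R,R]$, and let $f=A^\pm[u_n](\pm R)$. The zeros of $f$ have $M_k\le\eps$. They are therefore away from $iY$, and $|\log a_k|\lesssim M_k$ there. Thus $\log f$ is $O(\eps)$ plus a bounded multiple of the Cauchy transform of a measure of mass at most $\eps$. By the weak $(1,1)$ inequality, $f-1$ is small in measure, uniformly in $n$. So is $B^\pm(\pm R)$.

The propagators from $\pm R$ to $0$ converge uniformly on $iY$. Hence $m^\pm[u_n](0)$ is Cauchy in measure. Finally, $0\le\log|a[u_n]|\le C_R+\log|A^-(-R)A^+(R)|$, and the last term is $O(\eps)$ in $L^1(Y)$.
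\end{proof}

\begin{proof}[Proof of Theorem \ref{trace}]
Lemmas \ref{jost}(c) and \ref{classA}(b) give $\nu[u](\{1\})=\pi N$ with $N$ a nonnegative integer. On the ray $\arg\ka=\pi/3$, Lemma \ref{jost}(b) gives
\[
|\ka|^3\log|a|\le C\int\min(u^2,|\ka|^2|u|)\,dx\to0\qquad(\ka\to0),
\]
so there is no atom at $0$. Absolute continuity on $(0,1)$ follows from \eqref{L1} and Lemmas \ref{classA}(a) and \ref{measure}.
\end{proof}

\begin{lemma}\label{split}
Let $u_n$ be bounded in $L^2$ and converge to $w$ in $L^2_{\rm loc}$. Let $R_n\to\infty$ slowly enough. Along a subsequence, $a[u_n\one_{\pm x>R_n}]\to a_\pm\in\cA$ and, for each $x$,
\[
m^\pm[u_n](x)\to a_\pm\,m^\pm[w](x),\qquad a[u_n]\to a_-\,a[w]\,a_+ ,
\]
locally uniformly in $\HH$.
\end{lemma}

\begin{proof}
We may assume that $\|u_n-w\|_{L^2(-2R_n,2R_n)}\to0$. Lemma \ref{classA} provides $a_\pm$. The $L^2$ norm of $u_n$ on $(-2R_n,-R_n)$ tends to zero, so \eqref{volt} gives $m^-[u_n](-R_n)\to(a_-,0)$. The solution of \eqref{AB} with value $(1,0)$ at $-R_n$ converges to $m^-[w]$ by Lemma \ref{jost}(a). The error in the data remains small by \eqref{energy}. The argument for $m^+$ is the same.
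\end{proof}

\section{Reflectionless potentials}

\begin{lemma}\label{remove}
Let $k$ be an eigenvalue of a potential $u$.
\begin{enumerate}
\item[(a)] If $k$ is not real, two Darboux steps with parameters $\zeta(k),\zeta(\bar k)$ take $1+u$ to $1+\tilde u$, where $\tilde u$ is a potential and $a[\tilde u]=a[u]/a_k$.
\item[(b)] If $k$ is real with level $\ell$, one step with parameter $\zeta(k)$ takes $1+u$ to $-(1+\tilde u)$, where $\tilde u$ is a potential and $a[\tilde u]=e^{-2\pi\ell/\ka}a[u]/a_k$.
\item[(c)] If two real eigenvalues $k<k'$ have the same level, then removing $k$ and afterwards $k'$ lowers the charge by one.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda=\zeta(k)$, let $\chi$ be the eigenfunction, and let $D$ be as in \eqref{Darb}. In case (b) put $\cD=\sigma_3D$. In case (a) perform a second step $D'$ with the solution $D(\bar\lambda)\bar\chi$, and put $\cD=D'D$. This is a monic quadratic matrix polynomial. Its determinant has simple zeros at $\lambda,\bar\lambda,-\bar\lambda,-\lambda$, with kernels spanned by $\chi,\bar\chi,J\bar\chi,J\chi$. These data determine $\cD$ by Liouville's theorem. They are invariant under conjugation, so $\cD$ has real coefficients and $\tilde u$ is real.

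As $x\to\pm\infty$, the direction of $\chi$ tends to that of $e_\mp$, with an error in $L^2$. Comparing kernels shows that $\cD$ tends to $(\cU_0\pm k)(\cU_0\pm\bar k)$ in case (a), and to $\cU_0\pm k$ in case (b). These limits commute with $\cU_0$, so $\tilde u\in L^2$. At $\zeta=0$ the propagator of \eqref{Lx} is $\exp(J\int q)$, whence
\begin{equation}\label{rot}
\cD(x,0)=\exp\Big(J\int_{x'}^x(\tilde u-u)\Big)\cD(x',0).
\end{equation}
Here we used that $\cD(x,0)$ is a positive multiple of a rotation. In particular the improper integral $c=\int(\tilde u-u)$ converges. Applying $\cD$ to the Jost solutions gives
\[
a[\tilde u]=r(\ka)\,e^{c/\ka}a[u],
\]
where $1/r$ is the rational factor of $a_k$.

In case (b), \eqref{pruf} gives $\tilde u-u=2\vartheta_x$, with $\vartheta$ the angle of $\chi$. The claim follows from \eqref{turn}.

In case (a), the rotation $|\lambda|^{-2}\cD(x,0)$ is a continuous function of $\arg\lambda$ and of the direction of $\chi(x)$ in $\C P^1$. It is the identity on real directions. Since $\C P^1$ is simply connected, \eqref{rot} shows that $c$ is a continuous function of $k$ alone. It tends to $0$ as $k\to\infty$ along $\arg k=\pi/4$, because the directions of $e_\pm$ become real. Applying \eqref{rot} to $e_+$ at $\ka=i$ gives $e^{ic}=r(i)=e^{2i\alpha(k)}$. Hence $c=2\alpha(k)$.

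For (c), let $\chi'$ be the eigenfunction for $k'$. After the removal of $k$ it becomes $\sigma_3D(\zeta(k'))\chi'$, with some level $\tilde\ell$. The matrix $D(\zeta(k'))$ is positive definite, so it turns vectors by less than $\pi/2$. By \eqref{turn},
\[
\pi(\ell+\tilde\ell)=-2\arctan k'+E(k,k'),
\]
where $E$ is the difference of these turning angles at $x=\pm\infty$. The right side is continuous in $(k,k')$. It lies in $\pi\mathbb Z$, since the limits of $\cD$ preserve the lines spanned by $e_\pm$. As $k'\to\infty$ we have $E\to0$. So $\ell+\tilde\ell=-1$, and (b) applies.
\end{proof}

The next lemma shows that the charge becomes visible in the discrete spectrum of approximations.

\begin{lemma}\label{detect}
Suppose that $u$ has no eigenvalue and $N[u]>0$. There are $u_n\in C_c^\infty$ with simple real eigenvalues, converging to $u$ in $L^2$ (in $H^1$ if $u\in H^1$), each of which has
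\begin{enumerate}
\item[(i)] a non-real eigenvalue with $\alpha>1$, or
\item[(ii)] a real eigenvalue with $\delta'>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with any approximations in $C_c^\infty$. By \eqref{var} and Sard's theorem, adding a suitable small multiple of a nonnegative bump makes the real eigenvalues simple. By Lemma \ref{jost}(c), fix $\eps\in(0,1)$ such that $|a[u_n]-1|<1/2$ on $[i,i+\eps]$ for all $n$.

Along the polygonal path $+\infty\to\eps\to\eps+i\to i$, the increment of $\arg a[u]$ is $2\pi N[u]$. For large $n$, $\arg a[u_n]$ has the same increment. Along $\mathcal P$ it has increment $2\pi N[u_n]$. If $N[u_n]=0$, the argument principle gives a zero in the rectangle $(0,\eps)+i(0,1)$, where $\alpha>1$. If $N[u_n]>0$, Lemma \ref{lev} gives (ii).
\end{proof}

\begin{proposition}\label{class}
Let $w$ be reflectionless.
\begin{enumerate}
\item[(a)] If $w$ has finitely many eigenvalues, it is a multi-soliton. If it has one eigenvalue and charge zero, it is a positive soliton or a breather.
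\item[(b)] If $w$ has infinitely many eigenvalues, all with the same velocity, it is a uniform limit of multi-solitons $W$ such that $a[W]$ divides $a[w]$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Remove the eigenvalues by Lemma \ref{remove}, always taking the largest real one first. The charge does not increase. Since Darboux steps are invertible, we may assume that $a[w]=e^{-2\pi N/\ka}$. If $N=0$, then $w=0$ by \eqref{mass}. This also proves the second assertion.

We continue by induction on $N$. Take approximations $w_n$ from Lemma \ref{detect}. In case (i) remove the non-real eigenvalue. In case (ii), the largest real eigenvalue with $\delta'>0$ either has level $-1$, or has the same level as the next larger one. Remove it, respectively both. In all cases at most two steps give a potential $\tilde w_n$ such that $a[\tilde w_n]$ divides $a[w_n]$ and
\[
\|\tilde w_n\|_{L^2}^2\le\|w_n\|_{L^2}^2-4 .
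\]
Since $a[w]$ has no zeros, the removed eigenvalues approach $[0,i]$. Along a subsequence the parameters of the steps converge to points of $[0,1]$, and the projections $P(0)$ converge. By continuous dependence for \eqref{Lx}, the steps converge to Darboux steps, and $\tilde w_n$ converges in $L^2_{\rm loc}$ to a potential $\tilde w$. By Lemma \ref{split}, $a[\tilde w]$ divides $a[w]$. So $\tilde w$ is reflectionless and has no eigenvalue. It has smaller mass than $w$, hence smaller charge. A step with parameter $0$ is trivial, so the induction is complete.

(b) The eigenvalues $k_j$ are bounded, and all but finitely many are non-real. From $\zeta^2=(k-i)(k+i)$ we get $\re\zeta(k)\le\re k+\frac12|k+i|\alpha(k)$. Thus $\sum\re\zeta(k_j)<\infty$. For large $K$, remove $k_{K+1},k_{K+2},\dots$ in turn. The resulting potentials converge uniformly to some $W_K$ with
\[
\|W_K-w\|_{L^\infty}\le4\sum_{j>K}\re\zeta(k_j).
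\]
By Lemma \ref{split}, $a[W_K]$ divides $e^{-2\pi N[w]/\ka}\prod_{j\le K}a_{k_j}$. Now apply (a).
\end{proof}

\section{Limit profiles}

From now on $u$ solves \eqref{G} with $u_0\in H^1$, and $a=a[u_0]$. Constants may depend on $u_0$ and on the compact range of $\ka$ under consideration.

\begin{lemma}\label{T}
We have $a[u(t)]=a$. Let $t\ge0$, $x,x_0\in\R$ and $\Lambda=1+t+|x-x_0|$. There are a real number $s=O(\Lambda^{1/2})$ and a matrix $T(\ka)$, holomorphic off $[-i,i]$, such that
\begin{equation}\label{Tm}
T\,m^\pm[u_0](x_0)=e^{\mp\Theta}m^\pm[u(t)](x),\qquad \Theta=\ka(x-x_0)-4\ka^3t-s/\ka .
\end{equation}
For imaginary $\ka$ outside $[-i,i]$, $T$ is unitary. Near such points $\|T\|\le Ce^{C\Lambda|\re\ka|}$.
\end{lemma}

\begin{proof}
First let $u$ be Schwartz, and put $\Phi=\ka x-4\ka^3t-\ka^{-1}\int_{-\infty}^xu$. Since $\int u$ is conserved, the Jost solutions $e^{\mp\Phi}m^\pm$ also solve \eqref{Lt}. So $a$ is conserved. Formula \eqref{Tm} holds with $T$ the propagator of \eqref{Lx}--\eqref{Lt} from $(x_0,0)$ to $(x,t)$, written in the basis $e_\pm$, and with $s=\int_{-\infty}^xu(t)-\int_{-\infty}^{x_0}u_0$.

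Replacing both sharp cutoffs in $s$ by one smooth cutoff $\varphi$ of width $\Lambda$ costs $O(\Lambda^{1/2})$. Also $\partial_t\int\varphi u=\int\varphi'''u+\varphi'(6u^2+2u^3)=O(1/\Lambda)$. This bounds $s$.

The Hermitian parts of the matrices in \eqref{Lx} and \eqref{Lt} are $O(|\re\zeta|(1+|u_x|))$. Propagate in time at a point $x'\in[x_0,x_0+1]$ where $\int_0^t|u_x(x',t')|\,dt'\le Ct$. This gives the bound on $T$. For imaginary $\zeta$ the vectors $e_\pm$ are orthogonal and of equal length, so $T$ is unitary. The general case follows by approximation and Montel's theorem.
\end{proof}

\begin{proposition}\label{profile}
Let $t_n\to\infty$ and $u(\cdot+x_n,t_n)\to w$ locally uniformly. Then $w$ is reflectionless. If $k$ is an eigenvalue of $w$, then $x_n/t_n\to v(k)$.
\end{proposition}

The proof occupies the rest of this section. We treat separately the open half-plane $\HH$ (Region I), the ray $i(1,\infty)$ (Region II) and the segment $i(0,1)$ (Region III). By Lemma \ref{split}, along a subsequence
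\begin{equation}\label{add}
a=a_-a[w]a_+,\qquad \nu[u_0]=\nu_{a_-}+\nu[w]+\nu_{a_+}.
\end{equation}
Fix $x,x_0$ and apply Lemma \ref{T} at $(x_n+x,t_n)$. Abbreviate $m_0^\pm=m^\pm[u_0](x_0)$ and $m_n^\pm=m^\pm[u(t_n)](x_n+x)$. Then $m_n^\pm\to a_\pm m^\pm[w](x)$, and \eqref{Tm} gives, for every $e\in\C^2$,
\begin{equation}\label{key}
a\,T_ne=e^{\Theta_n}\det(e,m_0^+)\,m_n^-+e^{-\Theta_n}\det(m_0^-,e)\,m_n^+ .
\end{equation}
We may assume that $(x_n,t_n)/\Lambda_n\to(\xi,\tau)\ne(0,0)$. Away from $\ka=0$,
\begin{equation}\label{sign}
\frac{\Theta_n}{\Lambda_n}\to\theta:=\xi\ka-4\tau\ka^3,\qquad \re\Theta_n=\Lambda_n\re\ka\,\big(\xi-\tau v(\ka)+o(1)\big).
\end{equation}
We write the arguments for points where $\xi-\tau v>0$. Where $\xi-\tau v<0$, exchange the indices $\pm$ and replace $\Theta_n$ by $-\Theta_n$. There is at most one $y>0$ with $\xi=\tau v(iy)$.

\subsection{Region I}
Let $k\in\HH$ and $\xi>\tau v(k)$. Near $k$ and away from the zeros of $a$, \eqref{key} shows that $F_n=e^{-\Theta_n}T_n$ converges to the rank one matrix
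\begin{equation}\label{F}
Fe=\frac{\det(e,m_0^+)\,m^-[w](x)}{a[w]\,a_+}.
\end{equation}
By the maximum principle $F$ is holomorphic at $k$. Jost vectors do not vanish, so $a[w](k)\ne0$. Thus every eigenvalue of $w$ satisfies $\xi=\tau v(k)$. This forces $\tau\ne0$ and $x_n/t_n\to v(k)$.

\subsection{Region II}
Here $\eta=O(\re\ka)$ in Lemma \ref{jost}(b). So all Jost vectors, and the functions $a$, $a_\pm$, are bounded by $e^{C\re\ka}$.

\emph{Step 1: away from the stationary point.} Let $y>1$ and $\xi>\tau v(iy)$. Let $\Omega\subset\HH$ be a small half-disc centered at $iy$. By \eqref{key} and \eqref{sign}, $\|F_n\|\le C/|a|$ on the arc of $\Omega$, while $\|F_n\|=1$ on the diameter. Since $a$ is bounded, $\log|a|$ is integrable with respect to harmonic measure. On the arc, the harmonic measure seen from $\ka$ near $iy$ is at most $C\re\ka$ times the one seen from a fixed point. As $\log\|F_n\|$ is subharmonic, we get $\|F_n\|\le e^{C\re\ka}$ near $iy$. By \eqref{F},
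\[
\big|A^-[w](x)\,A^+[u_0](x_0)\big|\le e^{C\re\ka}\,|a[w]| .
\]
Now \eqref{bd} gives $\nu[w]\le\nu[w\one_{(-\infty,x)}]+\nu[u_0\one_{(x_0,\infty)}]$ on a neighborhood of $y$ which does not depend on $x,x_0$. The total mass of the right side tends to zero as $x\to-\infty$ and $x_0\to+\infty$. So $\nu[w]=0$ near $y$.

\emph{Step 2: no atoms.} An atom at the stationary point would be a soliton of infinite order, of the kind found for NLS in \cite{BLM}. Fix $y>1$ and put $p=\ka-iy$ and $\mu=\gamma^2(iy)\,\nu[u_0](\{y\})$. In a half-disc centered at $iy$ we have $a=e^{-\mu/p}\tilde a$ with $\tilde a$ bounded.

Apply a linear form $\omega$ to \eqref{key} and write the result as $ah_n=f_n+g_n$, where $h_n=\omega(T_ne)$. With primes denoting $\ka$-derivatives, consider
\[
Z_n=\frac{f_n'g_n-f_ng_n'}{\Lambda_n}=\frac{a'h_ng_n+a\,(h_n'g_n-h_ng_n')}{\Lambda_n}.
\]
In the first expression the exponentials cancel. By Cauchy's estimates, $|Z_n|\le C$ where $\re\ka\ge1/\Lambda_n$, in a slightly smaller half-disc. Moreover
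\[
Z_n\to Z=2\theta'a_-a_+\,\omega(m^-[w])\,\omega(m^+[w])\det(e,m_0^+)\det(m_0^-,e).
\]
On the line $\re\ka=1/\Lambda_n$ we use the second expression. By Lemma \ref{T} and Cauchy's estimates, $h_n,g_n,\tilde a$ are $O(1)$ there and their derivatives are $O(\Lambda_n)$. So $p^2e^{\mu/p}Z_n$ is bounded on this line, uniformly in $n$. It is also bounded on the arc. The maximum principle gives, in the limit,
\[
|Z|\le C|p|^{-2}|e^{-\mu/p}| .
\]

Let $e$ and $\omega$ each run over three pairwise independent choices. This yields the same bound for $|\theta'a_-a_+|$ times the product of the norms of the four Jost vectors. Changing the point at which a Jost vector is evaluated changes its norm by a bounded factor. Also $|\theta'|\gtrsim|p|$ near $iy$. Therefore, for every $R$ and small $p$,
\[
\big|a_-a_+\,A^-[w](-R)\,A^+[w](R)\,A^-[u_0](-R)\,A^+[u_0](R)\big|\le C_R|p|^{-3}|e^{-\mu/p}| .
\]
The function on the left belongs to $\cA$. Apply \eqref{atom} and let $R\to\infty$. We obtain $(\nu_{a_-}+\nu_{a_+})(\{y\})\ge\nu[u_0](\{y\})$. By \eqref{add}, $\nu[w](\{y\})=0$.

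\subsection{Region III}
By Theorem \ref{trace}, $\nu[w]$ has no atoms in $(0,1)$. So it suffices to consider a short compact interval $Y\subset(0,1)$ such that $\xi>\tau v$ on the closed half-disc $\overline\Omega$ with diameter $iY$.

Choose Schwartz solutions $u_n$ with $u_n(0)\to u_0$ and $u_n(t_n)-u(t_n)\to0$ in $H^1$. In this subsection $m_n^\pm$, $\Theta_n$ and $a_\pm$ are computed from $u_n$, with $x_0=0$, and $a_n=a[u_n]$. Formulas \eqref{add} and \eqref{sign} remain valid.

On $iY$ the system \eqref{Lx}--\eqref{Lt} is real. Hence the conjugate of a solution is a solution, and
\begin{equation}\label{jump}
A_n^-=a_n\overline{A_n^+}+b_ne^{-2\Theta_n}B_n^+,\qquad |a_n|^2-|b_n|^2=1 .
\end{equation}
Here $b_n=\overline{A^+}B^--\overline{B^+}A^-$, evaluated at $x=t=0$. By Lemma \ref{measure}, $a_nb_n$ converges in measure and $\log|a_n|$ is uniformly integrable. Put
\[
H_n=\frac{e^{-2\Theta_n}B_n^+}{a_nA_n^-}.
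\]
From \eqref{jump} we get $|A_n^+|\le2|a_nA_n^-|$, so $|H_n|\le2$ on $iY$.

We claim that $H_n\to0$ weak-$*$ in $L^\infty(Y)$. Every zero of $a_nA_n^-$ in $\overline\Omega$ has $M_k>2\pi$. By \eqref{mass} their number is bounded. Let $P_n$ be the Blaschke product for $\HH$ with these zeros.

The function $\log^+|a_nA_n^-|$ has bounded integral over the diameter, by \eqref{L1}. On the arc, it and $\log^+|B_n^+|$ are $O(1/\re\ka)$ by Lemma \ref{jost}(b). This is integrable with respect to harmonic measure, whose density on the arc is $O(\re\ka)$. Since $a_nA_n^-$ has a nonzero limit in $\Omega$, Jensen's inequality also bounds the integral of $\log^-|a_nA_n^-|$. Hence the integral of $\log^+|H_n|$ over the arc is bounded.

It follows that the holomorphic functions $P_nH_n$ are uniformly bounded near each interior point of $iY$. They tend to zero in $\Omega$ by \eqref{sign}, so their boundary values tend to zero weak-$*$. Along a subsequence, $P_n$ converges almost everywhere on $iY$ to a unimodular function. This proves the claim.

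By \eqref{jump}, $a_n\overline{A_n^+}/A_n^-=1-a_nb_nH_n$. Therefore
\[
\log|a_n|+\log|A_n^+|-\log|A_n^-|\le\min\big(-\re(a_nb_nH_n),\ \log(2|a_n|^2)\big).
\]
Integrate against a nonnegative test function on $Y$. Where $|a_nb_n|\le K$ use the first bound. For all but countably many $K$, its integral tends to zero by the claim. On the complement use the second bound, whose integral is uniformly small for large $K$. By \eqref{L1} and Lemma \ref{classA}(a), we conclude that in the interior of $Y$
\[
\nu[u_0]\le\nu_{a_-}+\nu[w\one_{(-\infty,x)}].
\]
Letting $x\to-\infty$ and using \eqref{add} gives $\nu[w]=0$ there.

Thus $\nu[w]$ is supported on $\{0,\pm1\}$. By Theorem \ref{trace}, $w$ is reflectionless, and Proposition \ref{profile} is proved.

\section{Long-time asymptotics}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $w_1,\dots,w_L$ have been found. If the remainder in \eqref{dec} tends to zero uniformly, stop. Otherwise let $x_n^{L+1}$ be a point where its modulus is largest. Pass to a subsequence along which $u(\cdot+x_n^{L+1},t_n)$ converges, weakly in $H^1$ and locally uniformly, to some $w_{L+1}\ne0$. The centers separate, so $\sum\|w_l\|_{H^1}^2<\infty$. The supremum of the $L$-th remainder tends to $|w_{L+1}(0)|$, and a diagonal argument gives \eqref{dec}.

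By Proposition \ref{profile}, each $w_l$ is reflectionless and (2) holds. Proposition \ref{class} gives (3). Applying Lemma \ref{split} at each of the first $L$ centers, we obtain
\[
a[u_0]=g_L\prod_{l\le L}a[w_l],\qquad g_L\in\cA .
\]
The function $g_L$ is the product of the limits of $a[u(t_n)\one_{I}]$, where $I$ runs over the components of the complement of $\bigcup_{l\le L}[x_n^l-R_n,x_n^l+R_n]$. By \eqref{dec}, Lemma \ref{jost}(d) and Hurwitz's theorem, $g_L$ has no zero in a given compact subset of $\HH$ once $L$ is large. This and the additivity of the measures prove (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cont}]
By Theorem \ref{main}, \eqref{mass} and Proposition \ref{class}, the nonzero profiles are positive solitons and breathers, one for each $k_j$. The centered ones with eigenvalue $k_j$ form a compact set, parametrized by a point or a circle. Choose $x_j(t)$, and $W_j$ in this set, so that $\sup_xe^{-|x|}|u(x+x_j,t)-W_j(x)|$ is within $1/t$ of its infimum. By the theorem the infimum tends to zero. Along any sequence of times, every limit of $u(\cdot+x_j(t),t)$ then has the eigenvalue $k_j$. So $x_j(t)$ stays at bounded distance from the center of the only profile with this eigenvalue. The claims follow from \eqref{dec} and (2).
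\end{proof}

\begin{proof}[Proof of Corollary \ref{decay}]
If there is no eigenvalue and no charge, all profiles vanish by \eqref{mass}. If there is an eigenvalue, apply Lemma \ref{jost}(d).

In the remaining case take the approximations $u_n$ of $u_0$ from Lemma \ref{detect}, and evolve them by \eqref{G}. Let $k_n$ be the eigenvalue in (i) or (ii), let $\lambda_n=\zeta(k_n)$, and let $\chi$ be its eigenfunction at time $t$. Then $\int\re\bar\chi_1\chi_2\ge0$. In case (i) the integral vanishes, since $\partial_x\im\bar\chi_1\chi_2=-2\im\lambda_n\re\bar\chi_1\chi_2$. In case (ii) use \eqref{var}, noting that $\delta'$ cannot change sign in time at a simple eigenvalue. Integrating
\[
\partial_x(|\chi_1|^2-|\chi_2|^2)=2\re\lambda_n|\chi|^2+4(1+u_n)\re\bar\chi_1\chi_2
\]
therefore gives $\|u_n(t)\|_{L^\infty}\ge\re\lambda_n$.

Suppose that $\re\lambda_n\to0$ along a subsequence. Then we are in case (i). Removing $k_n$ from $u_n(0)$ lowers the mass by at least $4$, and changes the potential by $o(1)$ uniformly. This contradicts the weak lower semicontinuity of the $L^2$ norm. Hence $\|u(t)\|_{L^\infty}\ge\liminf\re\lambda_n>0$ for all $t$.
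\end{proof}

\end{document}
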